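\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\AUT}{\mathscr{A}\mathrm{ut}}
\newcommand{\Innbar}{\overline{\mathrm{Inn}}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\LC}{\mathrm{LC}}
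\newcommand{\id}{\mathrm{id}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cH}{\check{\mathrm{H}}}

\title{Hyperfinite 2-vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every connected space with countable homotopy groups classifies the 2-vector bundles whose fibre is a suitable hyperfinite von Neumann factor. The factor is of type III$_0$, and the given space is the classifying space of its full automorphism group. This yields a Dixmier--Douady theorem in every degree, exhibits the string group and all higher connected covers of compact Lie groups as automorphism groups of factors, and represents each reduced cohomology group of topological modular forms by 2-vector bundles. The proof combines a measurable geometric realization of simplicial groups with a construction of ergodic flows with prescribed centralizer.
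\end{abstract}

\tableofcontents

\section{Introduction}

In the theory of Kristel, Ludewig and Waldorf \cite{KLW}, a 2-vector bundle is obtained by gluing algebra bundles along invertible bimodules. Their main theorem classifies the 2-vector bundles over a manifold $X$ with a given (Picard-surjective) fibre $A$ by the \v Cech cohomology $\cH^1(X,\AUT(A))$ with values in the automorphism 2-group of $A$. Two questions stand behind this theory. The first asks which objects of higher geometry, such as gerbes, higher gerbes and string structures, are bundles of algebras. The second, going back to Baas, Dundas and Rognes \cite{BDR}, asks which cohomology theories have 2-vector bundles as cocycles, and whether elliptic cohomology is one of them. Both lead to the problem of finding out which homotopy types occur as automorphism 2-groups.

Finite-dimensional algebras leave little room; for instance, only torsion gerbes are bundles of such algebras. String geometry therefore works with hyperfinite von Neumann factors \cite{ST,KLWstringor,KLWrep}. The factor of type I$_\infty$ accounts for all of $\mathrm{H}^3(X,\Z)$, by the theorem of Dixmier and Douady \cite{DD}. The factors of types II$_1$, II$_\infty$ and III$_1$, however, have contractible automorphism groups, and for type III$_\lambda$ with $0<\lambda<1$ one only finds a circle. This follows from the work of Popa--Takesaki \cite{PT} and Ozawa \cite{Ozawa}.

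In this paper we treat the remaining type, III$_0$, and show that here \emph{every} countable homotopy type occurs. We prove this relative to a compact Lie group, so as to include tangential structures. The result is the following; see Theorem~\ref{th:main}.

\begin{maintheorem}\label{th:A}
Let $B$ be a connected CW complex with countable homotopy groups. Then there is a hyperfinite factor $M$ of type \textup{III}$_0$ with separable predual and a weak equivalence $B\to\B\Aut(M)$. For every manifold $X$ it induces natural bijections
\[
[X,B]\;\cong\;\cH^1(X,\Aut(M))\;\cong\;\cH^1(X,\AUT(M)),
\]
so that $B$ classifies both the algebra bundles and the 2-vector bundles with fibre $M$.

Suppose in addition that $G$ is a compact Lie group and that $B\to\B G$ is a map which is surjective on fundamental groups. Then $M$ can be chosen such that this map is induced, up to homotopy, by a continuous surjective homomorphism $\Aut(M)\to G$ with local sections.
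\end{maintheorem}

Here $\Aut(M)$ is the group of \emph{all} $*$-automorphisms with its usual topology; the fibres carry no additional structure. Three special cases address the questions above; see Section~\ref{sec:applications}.

\begin{maincorollary}\label{co:B}
\begin{enumerate}[(a)]
\item For every $n\geq1$ there is a hyperfinite factor whose bundles are classified by $\mathrm{H}^n(X,\Z)$.
\item The string group, and more generally the $n$-connected cover of any connected compact Lie group $G$, has a model of the form $\Aut(M)\to G$ with $M$ a hyperfinite factor.
\item For every $n\in\Z$ there is a hyperfinite factor whose 2-vector bundles over connected manifolds $X$ are classified by the reduced cohomology $\widetilde{\mathrm{tmf}}{}^n(X)$ of topological modular forms.
\end{enumerate}
\end{maincorollary}

We point out the limits of these statements. The bundles are continuous, not smooth. The classifications are bijections of pointed sets, and we do not claim that addition corresponds to the tensor product of algebras. The factor is built from $B$, so (c) does not give an independent construction of $\mathrm{tmf}$, nor the field-theoretic description conjectured in \cite{ST}.

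The proof has four steps. First, we model the loop space of $B$ by a Polish group $\hat G$ of measurable simplicial maps (Section~\ref{sec:realization}). Second, we construct an ergodic action of an \emph{amenable} group whose centralizer is exactly $\hat G$. This is the central step. The group $\hat G$ is defined by commutation with operations that typically generate free groups, and we regain amenability by encoding these operations in triangular transformations. Third, we replace the amenable group by a single flow (Section~\ref{sec:centralizers}). Finally, we pass to the factor having this flow of weights (Section~\ref{sec:classification}).

We mention the closest earlier work. Our last step rests on the structure theorem of Kawahigashi--Sutherland--Takesaki \cite{KST} and on Ozawa's contractibility theorem \cite{Ozawa}, which reduce the homotopy type of $\Aut(M)$ to that of the centralizer of a flow. Dadarlat and Pennig \cite{DP} extended Dixmier--Douady theory to strongly self-absorbing C$^*$-algebras, where the resulting cohomology theories are governed by K-theory. Stolz and Teichner \cite{ST}, and recently Nishihara \cite{Nishihara}, built string groups from homomorphisms of $G$ into the outer automorphism group of a factor; in these models the string group is not the full automorphism group. Centralizers of ergodic actions were used by Deprez \cite{Deprez}, Vaes \cite{Vaes} and Novac--Vaes \cite{NV} to prescribe outer automorphism groups of non-hyperfinite factors, where the acting group need not be amenable. Our measurable realization combines Drinfeld's description of geometric realization \cite{Drinfeld} with measurable cochains in the style of Moore \cite{Moore}. Related models of classifying spaces and simplicial sets by random variables are due to Marin \cite{Marin1,Marin2}. The use of Michael's selection theorem in this context follows \cite{PT}.

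\section{2-vector bundles with a factor as fibre}\label{sec:bundles}

In this section we reduce the classification of 2-vector bundles to the homotopy type of $\Aut(M)$. Throughout, manifolds are smooth and second countable, and von Neumann algebras have separable predual. The group $\Aut(M)$ carries the u-topology (pointwise norm convergence on the predual) and $\U(M)$ the strong topology; both are Polish. We write $\B$ for Milnor's classifying space functor, which preserves weak (homotopy) equivalences.

As in \cite{KLWstringor}, the automorphism 2-group $\AUT(M)$ is given by the crossed module $i:\U(M)\to\Aut(M)$, where $i(a)$ is conjugation by $a$.

\begin{definition}[2-vector bundle with fibre $M$]
The 2-stack of \emph{2-vector bundles with fibre $M$} is obtained by applying the plus construction \cite{NS} to the presheaf of continuous maps into the one-object 2-groupoid $\mathscr{B}\AUT(M)$. Its set of isomorphism classes over $X$ is denoted by $\cH^1(X,\AUT(M))$.
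\end{definition}

Thus, an object is given over an open cover by continuous maps $\varphi_{\alpha\beta}$ into $\Aut(M)$ and $a_{\alpha\beta\gamma}$ into $\U(M)$ with
\[
i(a_{\alpha\beta\gamma})\,\varphi_{\beta\gamma}\,\varphi_{\alpha\beta}=\varphi_{\alpha\gamma},
\qquad
a_{\alpha\gamma\delta}\,\varphi_{\gamma\delta}(a_{\alpha\beta\gamma})=a_{\alpha\beta\delta}\,a_{\beta\gamma\delta}.
\]
This is the von Neumann version of the cocycle description in \cite[\S4]{KLW}. The gluing bimodules are $L^2(M)_{\varphi_{\alpha\beta}}$, and they form a 2-Hilbert bundle in the sense of \cite{KLWstringor}. An \emph{algebra bundle} with fibre $M$ is a locally trivial bundle with structure group $\Aut(M)$; it gives a 2-vector bundle with $a=1$.

\begin{proposition}\label{prop:algebrabundles}
If $M$ is an infinite factor, then $[X,\B\Aut(M)]=\cH^1(X,\Aut(M))\to\cH^1(X,\AUT(M))$ is bijective for every manifold $X$.
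\end{proposition}

\begin{proof}
The group $\U(M)$ is contractible by the argument of \cite{DD}. Namely, write $M\cong M\bar\otimes\mathcal{B}(L^2[0,1])$, let $v_\tau$ be the rescaling isometry onto $L^2[0,\tau]$, and let $\tau\to0$ in $a\mapsto v_\tau av_\tau^*+1-v_\tau v_\tau^*$.

Fix a 2-vector bundle $\mathscr{V}$. For $V\subseteq X$ open, let $\mathscr{L}(V)$ be the groupoid of pairs of an algebra bundle $\mathcal{A}$ over $V$ and a 1-isomorphism $\mathscr{P}:\mathcal{A}\to\mathscr{V}|_V$. A morphism is an algebra bundle isomorphism $\psi:\mathcal{A}\to\mathcal{A}'$ together with a 2-isomorphism $\mathscr{P}'\circ\psi\Rightarrow\mathscr{P}$. Then $\mathscr{L}$ is a stack which is locally non-empty. We have to show that $\mathscr{L}(X)$ is non-empty and connected.

Consider two objects over $V$. Locally we may trivialize $\mathcal{A}$, $\mathcal{A}'$ and $\mathscr{V}$, and represent $\mathscr{P},\mathscr{P}'$ by maps $\varphi,\varphi'$ into $\Aut(M)$. A morphism is then a pair of maps $(\psi,a)$ with $\varphi=i(a)\varphi'\psi$, in other words an arbitrary continuous map $a$ into $\U(M)$. A change of the choices transforms $a$ pointwise, by continuous crossed module operations. Hence the morphisms are the sections of a fibre bundle over $V$ with contractible fibre $\U(M)$. It follows that any two objects over any open set are isomorphic.

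Now cover $X$ by open sets $V_1,V_2,\dots$ over which objects exist. An object over $V_1\cup\dots\cup V_n$ can be glued to an object over $V_{n+1}$, as they are isomorphic over the intersection. Induction and descent produce an object over $X$.
\end{proof}

\section{Measurable realization}\label{sec:realization}

The aim of this section is to replace a map $B\to\B G$ by a homomorphism $\hat G\to G$, where $\hat G$ is a Polish group made of measurable functions with countably many values. We use \cite{GJ} for simplicial groups and \cite{Kechris} for Polish groups. Local connectivity ($\LC^k$) and the fibration criterion we need are recalled in Appendix~\ref{sec:appendix}.

\subsection{Definition and exactness}

Fix a compact Lie group $G$, which may be trivial. Let $\Omega:=[0,1]\times G$, with the product of Lebesgue and Haar measure. Let $\Omega_n\subseteq\Omega^{n+1}$ be the set of tuples $\omega=((t_0,g_0),\dots,(t_n,g_n))$ with $t_0<\dots<t_n$, and let $\partial_i:\Omega_n\to\Omega_{n-1}$ omit the $i$-th entry. We write $L^0$ for classes of measurable maps into a Polish group, with the Polish topology of convergence in measure.

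\begin{definition}[Measurable realization]
Let $H$ be a simplicial Polish group. Its \emph{measurable realization} is the closed subgroup
\[
R(H):=\Bigl\{f\in\prod_{n\geq0}L^0(\Omega_n,H_n)\ \Big|\ d_if_n(\omega)=f_{n-1}(\partial_i\omega)\text{ for all $n\geq 1$, all $i$ and almost all }\omega\Bigr\}.
\]
Countable simplicial groups are given the discrete topology.
\end{definition}

The group $J:=L^0([0,1],G)$ contains $G$ as the constant maps. It is contractible: reset a map to $1$ on $[0,\tau]$. It acts on $\Omega$ by $j\cdot(t,g):=(t,j(t)g)$, and hence continuously on $L^0(\Omega_n,H_n)$ and on $R(H)$ by ${}^jf(\omega):=f(j^{-1}\omega)$.

\begin{lemma}\label{lem:cone}
Let $N\subseteq H$ be a simplicial subgroup such that all $N_n$ are Borel. Let $v_n:\Omega_n\to H_n$ be Borel maps with
\begin{equation}\label{eq:modN}
d_iv_n(\omega)\in v_{n-1}(\partial_i\omega)N_{n-1}\quad\text{almost everywhere.}
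\end{equation}
Then there is $u\in R(H)$ with $u_n(\omega)\in v_n(\omega)N_n$ almost everywhere.
\end{lemma}

\begin{proof}
For $o\in\Omega$ and almost every $\omega\in\Omega_n$, let $o*\omega\in\Omega_{n+1}$ be obtained by inserting $o$ in its proper position, which we call $l=l(\omega)$. By Fubini's theorem we can fix $o$ such that \eqref{eq:modN} holds at $o*\omega$ for all $n$ and almost all $\omega\in\Omega_n$.

Put $\hat u_{-1}:=v_0(o)$. We construct Borel maps $\hat u_n$ on $\Omega_n$ such that, almost everywhere,
\[
\hat u_n(\omega)\in v_{n+1}(o*\omega)N_{n+1},
\qquad
d_i\hat u_n(\omega)=\hat u_{n-1}(\omega')\ \text{ whenever }\ \partial_i(o*\omega)=o*\omega'.
\]
The second condition prescribes all faces with $i\neq l$. By induction they form a horn $\Lambda^{n+1}_l\to H$, which lies over the simplex $v_{n+1}(o*\omega)N_{n+1}$ of $H/N$. Since $H\to H/N$ is a Kan fibration, a filler exists. By the Jankov--von Neumann theorem it can be chosen measurably in $\omega$, and then Borel after a change on a null set.

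Set $u_n(\omega):=d_l\hat u_n(\omega)$. This lies in $v_n(\omega)N_n$ by the choice of $o$. The relation $d_iu_n(\omega)=u_{n-1}(\partial_i\omega)$ holds because both sides are the face of $\hat u_n(\omega)$ that omits $o$ and the $i$-th entry of $\omega$.
\end{proof}

\begin{corollary}\label{co:exact}
If $p:H\to H'$ is a levelwise surjective morphism of simplicial Polish groups, then $R(p)$ is surjective with kernel $R(\ker p)$.
\end{corollary}

\begin{proof}
Compose a given element of $R(H')$ with Borel sections of the maps $p_n$, and apply Lemma~\ref{lem:cone} with $N=\ker p$.
\end{proof}

\subsection{The homotopy type}

Let $|H|$ be the geometric realization of the simplicial \emph{set} underlying $H$. A point $s=(s_0,\dots,s_m)\in\Delta^m$ cuts $[0,1]$ into consecutive intervals of lengths $s_0,\dots,s_m$. Let $k_s(t)\in[m]$ be the number of the interval containing $t$. For $\omega\in\Omega_n$, the map $k_{s,\omega}:[n]\to[m]$, $i\mapsto k_s(t_i)$, is monotone. We define
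\[
\rho:|H|\to R(H),\qquad\rho(h,s)_n(\omega):=k_{s,\omega}^*h\qquad(h\in H_m).
\]
This is well defined since $k_{\alpha_*s}=\alpha\circ k_s$ almost everywhere for monotone $\alpha$. It is continuous on each simplex, hence continuous, and it is natural in $H$. It is a homomorphism, because any two points of $|H|$ can be represented with the same $s$. If $H$ is countable, then $|H|$ is a topological group.

\begin{proposition}\label{prop:rho}
Let $H$ be a simplicial Polish group whose simplicial homotopy groups are countable. Then $R(H)$ is $\LC^k$ for all $k$, and $\rho$ is a weak equivalence.
\end{proposition}

\begin{proof}
Let $PH$ be the path group: $PH_n$ consists of the $h\in H_{n+1}$ whose zeroth vertex is $1$, and its $i$-th face map is $d_{i+1}$. The map $d_0$ gives an exact sequence
\[
1\to LH\to PH\to H^0\to1,
\]
where $H^0\subseteq H$ is the simplicial identity component and $\pi_kLH=\pi_{k+1}H$. The subgroup $H^0_0\subseteq H_0$ is analytic and of countable index, hence open by Pettis' theorem. So all $H^0_n$ are open, and we have a sequence of simplicial Polish groups. By Corollary~\ref{co:exact}, the sequence
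\begin{equation}\label{eq:path}
1\to R(LH)\to R(PH)\to R(H^0)\to1
\end{equation}
is exact.

We contract $R(PH)$. For $\tau\in[0,1]$ and $\omega\in\Omega_n$, let $\alpha_{\tau,\omega}:[n+1]\to[n+1]$ be the monotone map that sends $i+1$ to $0$ if $t_i<\tau$, and fixes all other elements. Put $f^\tau_n(\omega):=\alpha_{\tau,\omega}^*f_n(\omega)$. The identity $\alpha_{\tau,\omega}\,\delta^{i+1}=\delta^{i+1}\alpha_{\tau,\partial_i\omega}$ for the coface maps shows that $f^\tau\in R(PH)$. The map $(f,\tau)\mapsto f^\tau$ is continuous, and $f^0=f$, $f^1=1$, $1^\tau=1$. Thus $R(PH)$ is contractible. As $[0,1]$ is compact and $1$ stays fixed, $R(PH)$ is also $\LC^k$ for all $k$.

For $f\in R(H)$, the map $f_1$ joins almost any two values of $f_0$, so the class of $f_0(\omega)$ in $\pi_0H$ is essentially constant. This defines a continuous homomorphism from $R(H)$ to the discrete group $\pi_0H$, whose composition with $\rho$ is the canonical map. Its kernel is $R(H^0)$, which is therefore open, and which is path connected by \eqref{eq:path}. Hence $\rho$ is bijective on $\pi_0$.

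Both claims now follow by induction on $k$, simultaneously for all $H$. If $R(LH)$ is $\LC^{k-1}$ (a void condition for $k=0$), then $R(H^0)$ is $\LC^k$ by Lemma~\ref{lem:michael}(b), and so is $R(H)$. This proves the first claim. By Lemma~\ref{lem:michael}(c), \eqref{eq:path} is then a Serre fibration sequence. The map $\rho$ compares it with the fibration sequence $|LH|\to|PH|\to|H^0|$, and both total spaces are contractible. So $\rho$ is bijective on $\pi_k|H|$ if it is bijective on $\pi_{k-1}|LH|$.
\end{proof}

\begin{example}\label{ex:cocycles}
For a countable abelian group $A$ and the standard simplicial group $K(A,n)$, the measurable realization is the group of all measurable $f:\Omega_n\to A$ with $\sum_i(-1)^if\circ\partial_i=0$.
\end{example}

\subsection{Extensions of compact Lie groups}

Next we describe $G$ itself in terms of a countable simplicial group. If $G$ is trivial, one may take $\Gamma'=1$ below, and then $\hat G=R(\Gamma)$.

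\begin{lemma}\label{lem:cocycle}
There are a countable simplicial group $\Gamma'$ and measurable maps $\gamma_n:\Omega_n\to\Gamma'_n$ such that the formula $b(g)_n:=\gamma_n^{-1}\cdot{}^g\gamma_n$ defines a weak equivalence $b:G\to R(\Gamma')$.
\end{lemma}

\begin{proof}
Let $H$ be the singular complex of $G$, where $H_n=C(\Delta^n,G)$ has the uniform topology. Constant simplices define a homomorphism $\iota:G\to R(H)$. We claim that it is a weak equivalence. For $(h,s)\in H_m\times\Delta^m$ and $\tau\in[0,1]$, consider the element of $R(H)$ whose value at $\omega\in\Omega_n$ is the composition of $h$ with the affine map $\Delta^n\to\Delta^m$ given on vertices by
\[
e_i\mapsto(1-\tau)\,e_{k_s(t_i)}+\tau s.
\]
This defines a homotopy from $\rho$ to the composition of the evaluation map $|H|\to G$ with $\iota$. The evaluation map is a weak equivalence, so the claim follows from Proposition~\ref{prop:rho}.

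Choose a countable simplicial subgroup $\Gamma'\subseteq H$ whose inclusion is a weak equivalence. To obtain one, start with representatives of all homotopy classes, adjoin null-homotopies for the classes that vanish in $H$, and repeat the last step countably often. By Proposition~\ref{prop:rho}, $R(\Gamma')\to R(H)$ is a weak equivalence. Moreover, $H/\Gamma'$ is a contractible Kan complex.

We construct Borel maps $v_n:\Omega_n\to H_n$ that satisfy \eqref{eq:modN} for $N=\Gamma'$ as well as $v_n(g\omega)=g\,v_n(\omega)$. Put $v_0(t,g):=g$. For $n\geq1$, the cosets $v_{n-1}(\partial_i\omega)\Gamma'_{n-1}$ form a map $\partial\Delta^n\to H/\Gamma'$ for all $\omega$ in a $G$-invariant conull set. On the slice $\{g_0=1\}$ we choose $v_n(\omega)$ measurably so that it represents a filler. Then we extend $v_n$ equivariantly.

By Lemma~\ref{lem:cone} there are measurable $\gamma_n:\Omega_n\to\Gamma_n'$ with $u:=(v_n\gamma_n)_n\in R(H)$. The equivariance of $v_n$ gives
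\[
b(g)=u^{-1}\cdot\iota(g)\cdot{}^gu .
\]
Hence $b(g)$ satisfies the face relations and lies in $R(\Gamma')$. The defining formula shows that $b$ is continuous. The map $g\mapsto{}^gu$ factors through the contractible group $J$. Therefore $b$, as a map to $R(H)$, is homotopic to the weak equivalence $u^{-1}\iota u$, and so $b:G\to R(\Gamma')$ is a weak equivalence.
\end{proof}

We fix $\Gamma'$, $\gamma$ and $b$. Since $b(gg')=b(g)\cdot{}^gb(g')$, the map $g\mapsto(b(g),g)$ is a homomorphism $G\to R(\Gamma')\rtimes J$.

\begin{definition}[Measurable extension]\label{def:extension}
Let $p:\Gamma\to\Gamma'$ be a levelwise surjective morphism of countable simplicial groups. The associated \emph{measurable extension} of $G$ is the Polish group
\[
\hat G:=\{(f,g)\in R(\Gamma)\rtimes G\mid p\circ f=b(g)\}.
\]
\end{definition}

\begin{proposition}\label{prop:extension}
The projection $\hat G\to G$ is surjective and has local sections. If $B$ is a connected CW complex with countable homotopy groups and $B\to\B G$ is surjective on $\pi_1$, then $p$ can be chosen such that this map lifts, up to homotopy, to a weak equivalence $B\to\B\hat G$.
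\end{proposition}

\begin{proof}
Consider the commutative diagram of topological groups
\[
\begin{tikzcd}
{|\Gamma|}\ar[r,"\rho"]\ar[d]&R(\Gamma)\rtimes J\ar[d]&\hat G\ar[l]\ar[d]\\
{|\Gamma'|}\ar[r,"\rho"]&R(\Gamma')\rtimes J&G.\ar[l]
\end{tikzcd}
\]
The right square is a pullback, and its vertical maps are surjective with kernel $R(\ker p)$ by Corollary~\ref{co:exact}. By Proposition~\ref{prop:rho} and Lemma~\ref{lem:michael}(c) they are Serre fibrations, and $\hat G\to G$ has local sections. The two maps $\rho$ and the lower right map are weak equivalences. Hence so is the upper right map.

The bottom row identifies $\B G$ with $|\overline{W}\Gamma'|$ up to weak equivalence. Write $B\simeq|K|$ with a countable reduced simplicial set $K$, and represent the given map by a simplicial map $K\to\overline{W}\Gamma'$. It is adjoint to a homomorphism $\Gamma^K\to\Gamma'$, where $\Gamma^K$ is Kan's loop group of $K$; this group is countable, and $K\to\overline{W}\Gamma^K$ is a weak equivalence. Put $\Gamma:=\Gamma^K\times_{\Gamma'}(\Gamma')^{\Delta^1}$, and let $p$ be evaluation at the free end. Then $\Gamma$ is countable, $\Gamma^K\to\Gamma$ is a weak equivalence over $\Gamma'$, and $p$ is a fibration. Being surjective on $\pi_0$, it is levelwise surjective. Applying $\B$ to the diagram finishes the proof.
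\end{proof}

\section{Centralizers of ergodic actions}\label{sec:centralizers}

In this section we construct an ergodic flow with centralizer $\R\times\hat G$. All measure spaces are standard, and all identities are understood almost everywhere. The \emph{centralizer} $\Aut_\Lambda(Z)$ of an action of $\Lambda$ on $Z$ is the group of nonsingular automorphisms commuting with the action. It is a closed subgroup of $\Aut(L^\infty(Z))$. If the action is ergodic and preserves a probability measure, then the centralizer preserves this measure too.

\subsection{Symmetries of measurable structures}

\begin{definition}[Measurable structure]
A \emph{measurable structure} consists of
\begin{itemize}
\item a probability space $W$ and a non-empty countable set $D$,
\item a countable amenable group $S$ that acts on $D$, and acts ergodically on $W$ preserving the measure,
\item a countable set $\mathcal{F}$ of families $F=(F_w)_{w\in W}$ of partially defined maps from $D$ to $D$, depending measurably on $w$.
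\end{itemize}
We require that $\mathcal{F}$ is invariant under the action $(sF)_w:=sF_{s^{-1}w}s^{-1}$. A \emph{symmetry} is a pair $(\theta,\pi)$ of a measure preserving automorphism $\theta$ of $W$ and a measurable family $(\pi_w)_{w\in W}$ of permutations of $D$ such that
\begin{equation}\label{eq:symmetry}
\theta s=s\theta,\qquad\pi_{sw}\,s=s\,\pi_w,\qquad F_{\theta w}\,\pi_w=\pi_w\,F_w\qquad(s\in S,\ F\in\mathcal{F}).
\end{equation}
The last equation includes equality of the domains.
\end{definition}

No amenability is assumed of the operations in $\mathcal{F}$. Let $Q:=\mathbb{F}_2^D$ be the compact ring of functions $D\to\mathbb{F}_2$, with its Haar measure, and let $Z:=W\times Q^{\Z}$. A symmetry acts on $Z$ by
\begin{equation}\label{eq:action}
(w,(x_i)_{i\in\Z})\mapsto(\theta w,(x_i\circ\pi_w^{-1})_{i\in\Z}).
\end{equation}

\begin{proposition}\label{prop:encoding}
There is an ergodic, measure preserving action of a countable amenable group $\Lambda$ on $Z$ such that \eqref{eq:action} is an isomorphism from the group of symmetries onto $\Aut_\Lambda(Z)$.
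\end{proposition}

\begin{proof}
For $F\in\mathcal{F}$ and $x\in Q$, let $F_w^*x$ be the function $x\circ F_w$, extended by zero. We consider the following measure preserving involutions of $Z$, each of which changes only one coordinate:
\[
\lambda_{ik}:x_i\mapsto x_i+x_k\quad(k<i),\qquad
\lambda_\times:x_2\mapsto x_2+x_0x_1,\qquad
\lambda_F:x_1\mapsto x_1+F_w^*x_0 .
\]
They generate a countable group $\Lambda_0$. The group $S$ acts by $s(w,(x_i)):=(sw,(x_i\circ s^{-1}))$. It commutes with $\lambda_{ik}$ and $\lambda_\times$, and $s\lambda_Fs^{-1}=\lambda_{sF}$. We put $\Lambda:=\Lambda_0\rtimes S$.

\emph{Amenability.} Consider the transformations that fix $w$ and all $x_i$ with $|i|>n$, and add to each $x_i$ with $|i|\leq n$ a function of $w,x_{-n},\dots,x_{i-1}$. They form a solvable group: the subgroups fixing $x_{-n},\dots,x_m$ form a normal series with abelian quotients. Every finitely generated subgroup of $\Lambda_0$ lies in one of these groups. Hence $\Lambda_0$ and $\Lambda$ are amenable.

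\emph{Ergodicity.} For each $i$, the set $\{x_k\mid k<i\}$ is almost surely dense in $Q$. So a measurable function that is invariant under $\lambda_{ik}$ for all $k<i$ does not depend on $x_i$. By Kolmogorov's zero-one law, if this holds for all $i$ in a set $I\subseteq\Z$, then the function depends only on $w$ and on the $x_j$ with $j\notin I$. In particular, a $\Lambda$-invariant function is an $S$-invariant function of $w$, and so it is constant.

\emph{The centralizer.} Symmetries act faithfully and commute with all generators. Conversely, let $\Phi\in\Aut_\Lambda(Z)$, with components $\theta:Z\to W$ and $\Phi_j:Z\to Q$. Commutation with $\lambda_{ik}$ says that $\theta$ and the $\Phi_j$ with $j\neq i$ are $\lambda_{ik}$-invariant, and that $\Phi_i\circ\lambda_{ik}=\Phi_i+\Phi_k$. By the previous paragraph, $\theta$ depends only on $w$, and $\Phi_j$ only on $(w,x_j)$. Furthermore,
\[
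\Phi_i(w,x+y)=\Phi_i(w,x)+\Phi_k(w,y)\qquad(k<i)
\]
for almost all $(w,x,y)$.

Fix a typical $w$ and $d\in D$, and put $e_j(x):=(-1)^{\Phi_j(w,x)(d)}$, so that $e_i(x+y)=e_i(x)e_k(y)$. Choose a character $\chi$ of $Q$ with $\int e_i\chi\neq0$. Multiplying by $\chi(x)$ and integrating over $x$ gives $e_k=\chi$ for all $k<i$. As $i$ is arbitrary, all $e_k$ are one and the same character. Hence $\Phi_k(w,x)=A_wx$ for a continuous additive map $A_w:Q\to Q$ that does not depend on $k$. The same argument applies to $\Phi^{-1}$, so $\theta$ is an automorphism of $W$ and almost all $A_w$ are bijective.

Commutation with $\lambda_\times$ gives $A_w(xy)=A_w(x)A_w(y)$ for almost all $x,y$, and then for all $x,y$ by continuity. A ring automorphism of $Q$ permutes the minimal non-zero idempotents, which are the indicator functions of the points of $D$. Since these span a dense subgroup, $A_wx=x\circ\pi_w^{-1}$ for a permutation $\pi_w$, which depends measurably on $w$. In the same way, commutation with $\lambda_F$ gives $A_wF_w^*=F_{\theta w}^*A_w$, which is the third equation in \eqref{eq:symmetry}. Commutation with $S$ gives the first two.
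\end{proof}

\subsection{The structure of a measurable extension}

\begin{proposition}\label{prop:amenable}
Every measurable extension $\hat G$ is isomorphic, as a topological group, to the centralizer of an ergodic, probability measure preserving action of a countable amenable group.
\end{proposition}

\begin{proof}
Let $W:=\Omega^{\N}$, with points $w=(w_j)_{j}=(t_j,g_j)_{j}$. Let $S$ be the group of finitary permutations of $\N$, acting by $(sw)_{s(j)}=w_j$. It is locally finite, and it acts ergodically by the Hewitt--Savage law. For a subset $\sigma\subseteq\N$ with $n+1$ elements, let $w_\sigma\in\Omega_n$ be the tuple of the $w_j$ with $j\in\sigma$, ordered by increasing $t_j$, and let $D_\sigma:=\{\sigma\}\times\Gamma_n$. Note that $(sw)_{s\sigma}=w_\sigma$. Let $D$ be the union of the $D_\sigma$ over all non-empty finite $\sigma$, with $s(\sigma,x):=(s\sigma,x)$. The set $\mathcal{F}$ consists of the following families, and is visibly $S$-invariant.
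\begin{enumerate}[(1)]
\item For each set $A\subseteq W$ of the form $\{t_j\in U\}$ or $\{g_i^{-1}g_j\in V\}$, with $U$ and $V$ in fixed countable bases: the identity of $D$ if $w\in A$, and the empty map otherwise.
\item For each $\sigma$ and $y\in\Gamma_n$: the map $(\sigma,x)\mapsto(\sigma,xy)$ on $D_\sigma$.
\item For each $\sigma$ with $n\geq1$ and $j\in\sigma$: the map $(\sigma,x)\mapsto(\sigma\setminus\{j\},d_ix)$ on $D_\sigma$, where $i$ is the position of $w_j$ in $w_\sigma$.
\item For each $\sigma$ and $y'\in\Gamma_n'$: the identity of the set $\{(\sigma,x)\mid\gamma_n(w_\sigma)\,p(x)=y'\}$.
\end{enumerate}

Let $(\theta,\pi)$ be a symmetry. By (1), $\theta$ preserves all functions $t_j$ and $g_i^{-1}g_j$. So $\theta w=g(w)\cdot w$ for a measurable map $g:W\to G$. As $\theta$ commutes with $S$, this map is $S$-invariant, hence a constant $g\in G$.

By (2), $\pi_w$ preserves each $D_\sigma$ and has the form $\pi_w(\sigma,x)=(\sigma,a_\sigma(w)x)$. The second equation in \eqref{eq:symmetry} reads $a_{s\sigma}(sw)=a_\sigma(w)$. Applying the Hewitt--Savage law to the permutations that fix $\sigma$ pointwise, we see that $a_\sigma$ depends only on the $w_j$ with $j\in\sigma$. Using all of $S$, we see that it is a function of $w_\sigma$, and that this function depends only on $n$. We may therefore write
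\begin{equation}\label{eq:fg}
\theta w=gw,\qquad\pi_w(\sigma,x)=(\sigma,f_n(gw_\sigma)\,x)
\end{equation}
with unique $f_n\in L^0(\Omega_n,\Gamma_n)$. Conversely, every pair of the form \eqref{eq:fg} is compatible with $S$, (1) and (2). It is compatible with (3) if and only if $f\in R(\Gamma)$. It is compatible with (4) if and only if $\gamma_n(g\omega)\,p(f_n(g\omega))=\gamma_n(\omega)$, that is, $p\circ f=b(g)$.

The composition of the maps \eqref{eq:fg} is $(f,g)(f',g')=(f\cdot{}^gf',gg')$. Hence the group of symmetries is $\hat G$, and Proposition~\ref{prop:encoding} provides a group isomorphism $\hat G\to\Aut_\Lambda(Z)$. If $(f,g)\to1$, then $\theta\to\id$ uniformly, and for each $d\in D$ the probability that $\pi_w(d)=d$ tends to one. So the measure preserving maps \eqref{eq:action} converge to the identity in measure. Thus the isomorphism is continuous, and it is a homeomorphism because both groups are Polish.
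\end{proof}

\subsection{From amenable groups to flows}

We now form a skew product over a transformation that has no symmetries except its powers. The base is the Hajian--Kakutani transformation \cite{HK}, and the cocycle comes from a standard orbit equivalence argument.

\begin{proposition}\label{prop:flow}
Let a countable amenable group $\Lambda$ act ergodically on a probability space $Z$, preserving the measure. Then there is an ergodic flow on a $\sigma$-finite measure space $\tilde Z$, all of whose orbits are null, such that
\[
\Aut_\R(\tilde Z)\cong\R\times\Aut_\Lambda(Z)
\]
as topological groups. This group contains the flow and preserves the measure.
\end{proposition}

\begin{proof}
\emph{The base.} In the 2-adic integers $\hat\Z_2$, let $C$ be the set of sums $\sum_{k\geq0}\varepsilon_k4^k$ with $\varepsilon_k\in\{0,1\}$. Let $\mu$ be the measure on $C$ for which the digits are independent and uniform. Every $\beta\in\hat\Z_2$ has a unique expansion in base $4$ with digits in $\{-1,0,1,2\}$, and the expansion is finite if and only if $\beta\in\Z$. The digits of a difference of two points of $C$ are the differences of their digits. This has two consequences.
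\begin{enumerate}[(i)]
\item Two points of $C$ differ by an integer if and only if all but finitely many of their digits agree.
\item If $\beta\notin\Z$, then $\mu(C\cap(C+\beta))=0$. Indeed, each of the infinitely many non-zero digits of $\beta$ leaves at most one value for the corresponding $\varepsilon_k$.
\end{enumerate}
By (i), $\mu$ extends to a $\sigma$-finite measure on $Y:=C+\Z$ that is invariant under integer translations. By (ii), $Y\cap(Y+\beta)$ is null unless $\beta\in\Z$.

\emph{The cocycle.} The equivalence relation in (i) is, up to a null set, the orbit relation of the odometer. All free ergodic probability measure preserving actions of countably infinite amenable groups are orbit equivalent \cite{OW}. Hence this relation is also the orbit relation of an action of $\Z\times\Lambda$ on $C$ that is isomorphic to a Bernoulli shift. In particular, the generator $\xi$ of the first factor acts ergodically. For equivalent $y,y'\in C$, let $c(y',y)\in\Lambda$ be the second component of the group element that carries $y$ to $y'$. Thus
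\begin{equation}\label{eq:c}
c(\xi y,y)=1,\qquad c(\lambda y,y)=\lambda\qquad(y\in C,\ \lambda\in\Lambda).
\end{equation}
Choose a Borel retraction $r:Y\to C$ with $r(y)-y\in\Z$, and extend $c$ by $c(y',y):=c(r(y'),r(y))$. Define a measure preserving transformation of $Y\times Z$ by
\[
T(y,z):=(y+1,c(y+1,y)z).
\]
The $T$-orbit of $(y,z)$ consists of the points $(y',c(y',y)z)$ with $y'\in y+\Z$. By \eqref{eq:c}, a $T$-invariant function restricts on $C\times Z$ to a $\Lambda$-invariant function of $z$ alone. So $T$ is ergodic.

\emph{The flow.} Let $\tilde Z:=Y\times Z\times[0,1)$ carry the suspension flow of $T$. It is ergodic and measure preserving, and its orbits are null because $\mu$ has no atoms. The group $\Aut_\Lambda(Z)$ acts on the factor $Z$ and commutes with the flow. We obtain a continuous injective homomorphism $\R\times\Aut_\Lambda(Z)\to\Aut_\R(\tilde Z)$ of Polish groups, and it remains to prove surjectivity.

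Let $\Sigma:=(\hat\Z_2\times\R)/\Z(1,-1)$. The map $\kappa:\tilde Z\to\Sigma$, $(y,z,t)\mapsto[y,t]$, carries the flow to translation by $[0,\tau]$, $\tau\in\R$. If $\Phi\in\Aut_\R(\tilde Z)$, then $\kappa\circ\Phi-\kappa$ is flow invariant, hence constant. After composing $\Phi$ with the flow we may assume that the constant is $[\beta,0]$. Then $y+\beta\in Y$ for almost all $y\in Y$, so $\beta\in\Z$. Composing with the flow once more, we achieve $\kappa\circ\Phi=\kappa$.

Now $\Phi(y,z,t)=(y,\varphi(y,z,t),t)$. Commutation with the flow shows that $\varphi$ does not depend on $t$, and that
\[
\varphi(y',c(y',y)z)=c(y',y)\,\varphi(y,z)\qquad(y'\in y+\Z).
\]
Taking $y'=\xi y$ on $C$, and then $y'=r(y)$, we see that $\varphi$ does not depend on $y$. Taking $y'=\lambda y$ shows that it commutes with $\Lambda$. Since $\Phi$ is a nonsingular automorphism, so is $\varphi$. Hence $\varphi\in\Aut_\Lambda(Z)$.
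\end{proof}

\section{Classification of hyperfinite 2-vector bundles}\label{sec:classification}

We now pass from flows to factors, prove the main theorem, and derive its applications.

\subsection{The factor of a flow}

An automorphism of a type III factor $M$ induces an automorphism of its flow of weights $\tilde Z$. This defines the Connes--Takesaki module, a continuous homomorphism $\md:\Aut(M)\to\Aut_\R(\tilde Z)$ \cite{CT}. We need the following two results about the closure $\Innbar(M)$ of the inner automorphisms.

\begin{theorem}\label{th:cited}
\begin{enumerate}[(a)]
\item \textup{\cite[Thm.~1]{KST}} If $M$ is a hyperfinite factor of type \textup{III}, then the kernel of $\md$ is $\Innbar(M)$.
\item \textup{\cite[Thm.~A]{Ozawa}} If $M\cong M\bar\otimes\mathcal{R}$, where $\mathcal{R}$ is the hyperfinite \textup{II}$_1$ factor, then $\Innbar(M)$ is contractible. This applies to all hyperfinite factors of type \textup{III}.
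\end{enumerate}
\end{theorem}

The module of a hyperfinite factor always splits \cite{SuT}. For our flows the factor and the splitting can be written down directly.

\begin{proposition}\label{prop:factor}
Let $\tilde Z$ be a flow as in Proposition~\ref{prop:flow}. Then there is a hyperfinite factor $M$ of type \textup{III}$_0$ with flow of weights $\tilde Z$, and $\md:\Aut(M)\to\Aut_\R(\tilde Z)$ is a homotopy equivalence with a continuous section.
\end{proposition}

\begin{proof}
Let $\mathcal{R}_{0,1}$ be the hyperfinite II$_\infty$ factor, equipped with a flow that scales the trace by $e^{-\tau}$; for instance, take the continuous core of the hyperfinite III$_1$ factor. The diagonal flow on $\mathcal{N}:=L^\infty(\tilde Z)\bar\otimes\mathcal{R}_{0,1}$ scales the product trace in the same way. Put
\[
M:=\mathcal{N}\rtimes\R .
\]
By Takesaki duality \cite[Ch.~XII]{Takesaki}, the continuous core of $M$ is $\mathcal{N}\bar\otimes\mathcal{B}(L^2(\R))$, and the flow on its centre is $\tilde Z$. As this flow is ergodic and not transitive, $M$ is a factor of type III$_0$. It is a crossed product of an injective algebra by $\R$, hence injective, hence hyperfinite \cite{Connes}.

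Each $\Phi\in\Aut_\R(\tilde Z)$ acts on $\mathcal{N}$ through the first tensor factor, commuting with the flow and preserving the trace. It therefore extends to an automorphism $\hat\Phi$ of $M$ that fixes the unitaries implementing $\R$. The homomorphism $\Phi\mapsto\hat\Phi$ is continuous, since it is implemented by the strongly continuous representation on $L^2(\tilde Z)$. The automorphism $\hat\Phi$ preserves the dual weight, and its canonical extension to the core is $\Phi\otimes\id$. Thus $\md(\hat\Phi)=\Phi$. By Theorem~\ref{th:cited}(a),
\[
\Aut(M)\cong\Innbar(M)\rtimes\Aut_\R(\tilde Z)
\]
as topological groups, and the claim follows from Theorem~\ref{th:cited}(b).
\end{proof}

\subsection{The classification}

\begin{theorem}\label{th:main}
Let $G$ be a compact Lie group, let $B$ be a connected CW complex with countable homotopy groups, and let $B\to\B G$ be surjective on $\pi_1$. Then there are a hyperfinite factor $M$ of type \textup{III}$_0$, a continuous surjective homomorphism $q:\Aut(M)\to G$ with local sections, and a weak equivalence $B\to\B\Aut(M)$ whose composition with $\B q$ is homotopic to the given map. For every manifold $X$, the induced maps
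\[
[X,B]\to\cH^1(X,\Aut(M))\to\cH^1(X,\AUT(M))
\]
are bijective.
\end{theorem}

\begin{proof}
Choose $\hat G$ as in Proposition~\ref{prop:extension}. By Propositions~\ref{prop:amenable} and~\ref{prop:flow} there is a flow $\tilde Z$ with centralizer $\R\times\hat G$. Let $M$ be the factor of Proposition~\ref{prop:factor}. The homomorphism $\Aut(M)\to\R\times\hat G\to\hat G$ is a homotopy equivalence with a continuous section, and we let $q$ be its composition with $\hat G\to G$. The statements about $q$ and $B$ now follow from Proposition~\ref{prop:extension}. The bijections follow from Proposition~\ref{prop:algebrabundles}, since $X$ is a CW complex.
\end{proof}

The first part of Theorem~\ref{th:A} is the case where $G$ is trivial.

\subsection{Higher gerbes, string structures and elliptic cohomology}\label{sec:applications}

Choosing for $B$ an Eilenberg--MacLane space, we find that the cohomology groups which classify higher gerbes also classify algebra bundles, with no torsion condition.

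\begin{corollary}
For every countable abelian group $A$ and every $n\geq1$ there is a hyperfinite factor $M$ with natural bijections
\[
\cH^1(X,\AUT(M))\cong\cH^1(X,\Aut(M))\cong\mathrm{H}^n(X,A).
\]
\end{corollary}

Here one can take $G=1$ and $\Gamma=K(A,n-1)$. Then $\Aut(M)/\Innbar(M)$ is the product of $\R$ with the group of measurable cocycles in Example~\ref{ex:cocycles}.

Next, let $B$ be the $(n+1)$-connected cover of $\B G$.

\begin{corollary}\label{co:string}
For every connected compact Lie group $G$ and every $n\geq0$ there are a hyperfinite factor $M$ and a continuous surjective homomorphism $q:\Aut(M)\to G$ with local sections, such that $\Aut(M)$ is $n$-connected and $q$ is an isomorphism on $\pi_k$ for all $k>n$.
\end{corollary}

For $G=\Spin(d)$ with $d\geq5$ and $n=3$, this says that $\Aut(M)$ is a string group. A string structure on a principal $\Spin(d)$-bundle $P$ is then a bundle of factors with fibre $M$, together with an isomorphism between its associated $\Spin(d)$-bundle and $P$. For $n=7$ and large $d$ one obtains the fivebrane group in the same way.

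\begin{remark}
The fibre of the stringor bundle of \cite{KLWstringor} is the hyperfinite III$_1$ factor. Its flow of weights is trivial, so by Theorem~\ref{th:cited} and Proposition~\ref{prop:algebrabundles} all 2-vector bundles with this fibre are isomorphic, as long as no further structure is retained. In contrast, the 2-vector bundle given by Corollary~\ref{co:string} determines the spin bundle together with its string structure up to isomorphism.
\end{remark}

Finally, let $E$ be an $\Omega$-spectrum, and let $B$ be the base point component of its $n$-th space. For connected $X$, the set $[X,B]$ is the kernel $\tilde E^n(X)$ of the restriction $E^n(X)\to E^n(\mathrm{pt})$.

\begin{corollary}
If $E$ has countable homotopy groups and $n\in\Z$, then there is a hyperfinite factor $M$ with a bijection
\[
\cH^1(X,\AUT(M))\cong\tilde E^n(X)
\]
that is natural in connected manifolds $X$. This applies in particular to $\mathrm{tmf}$ and $\mathrm{TMF}$.
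\end{corollary}

\appendix

\section{Polish groups and fibrations}\label{sec:appendix}

A topological group is $\LC^k$ if every neighbourhood $U$ of $1$ contains a neighbourhood $V$ of $1$ such that all maps $S^m\to V$ with $0\leq m\leq k$ are null-homotopic in $U$. The condition $\LC^{-1}$ is void. More generally, a family of subsets $Y_\alpha$ of a space is \emph{equi-$\LC^k$} if every neighbourhood $U$ of a point of their union contains a neighbourhood $V$ of that point such that, for all $\alpha$ and $m\leq k$, all maps $S^m\to V\cap Y_\alpha$ are null-homotopic in $U\cap Y_\alpha$.

We use the following case of Michael's selection theorem \cite[Thm.~1.2]{Michael}. Let $K$ be a compact metrizable space of dimension at most $k$. Let $(Y_x)_{x\in K}$ be a lower semicontinuous, equi-$\LC^{k-1}$ family of non-empty closed subsets of a complete metric space. Then through every point of every $Y_{x_0}$ there is a continuous selection defined near $x_0$.

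\begin{lemma}\label{lem:michael}
Let $q:G_1\to G_2$ be a continuous surjective homomorphism of Polish groups with kernel $N$, and let $k\geq0$.
\begin{enumerate}[(a)]
\item If $N$ is $\LC^{k-1}$ and $K$ is compact metrizable of dimension at most $k$, then every continuous map $f:K\to G_2$ lifts near any $x_0\in K$, with any prescribed value in $q^{-1}(f(x_0))$.
\item If $N$ is $\LC^{k-1}$ and $G_1$ is $\LC^k$, then $G_2$ is $\LC^k$.
\item If $N$ is $\LC^k$ for all $k$, then $q$ is a Serre fibration. If, moreover, $G_2$ is a compact Lie group, then $q$ has local sections.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $q$ is open, so the family $q^{-1}(f(x))$ is lower semicontinuous. Given a neighbourhood $U$ of $1$, choose $U_1$ with $U_1^2\subseteq U$. Then choose $V\subseteq U_1$ such that spheres of dimension less than $k$ in $V^{-1}V\cap N$ contract in $U_1\cap N$. Suppose such a sphere lies in $yV$ and in a coset of $N$. Translating by one of its points, we see that it contracts inside $yU$ and inside that coset. So the cosets are equi-$\LC^{k-1}$, and Michael's theorem applies.

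(b) Otherwise there are a neighbourhood $U$ of $1$ and maps $f_j:S^{m_j}\to U$, with $m_j\leq k$, which converge uniformly to $1$ and are not null-homotopic in $U$. They define a continuous map on the one-point compactification of $\coprod_jS^{m_j}$. By (a), almost all $f_j$ have lifts, and these converge uniformly to $1$. For large $j$ the lifts contract in $q^{-1}(U)$, a contradiction.

(c) By (a), the pullback of $q$ along any map from a cube has local sections. It is thus a locally trivial principal $N$-bundle, which gives the homotopy lifting property. For the last claim, apply (a) to the identity of $G_2$.
\end{proof}

\end{document}
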